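\documentclass[11pt,letterpaper]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{thmtools,thm-restate}

\declaretheorem{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem,style=definition]{definition}

\usepackage{url,hyperref}
\usepackage{tikz}
\usepackage{xspace}

\newcommand{\Oh}[1]{\mathcal{O}{\left(#1\right)}}
\newcommand{\Ot}[1]{\widetilde{\mathcal{O}}{\left(#1\right)}}
\newcommand{\Th}[1]{\Theta{\left(#1\right)}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}

\let\eps\varepsilon
\let\leq\leqslant
\let\geq\geqslant

\newcommand{\minw}{\ensuremath{\mathsf{MinWitness}}\xspace}
\newcommand{\prefix}{\ensuremath{\mathsf{PrefixProduct}}\xspace}
\newcommand{\thin}{\ensuremath{\mathsf{ThinProducts}_b}\xspace}
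\newcommand{\vbp}{\ensuremath{\mathsf{VertexBottleneck}}\xspace}
\newcommand{\heavy}{\ensuremath{\mathsf{AE\text{-}Heaviest}\Delta}\xspace}
\newcommand{\latest}{\ensuremath{\mathsf{LatestAncestor}}\xspace}

\title{Minimum Witnesses, Prefix Products,\\and the $n^{2.5}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Minimum Witness product of two $n\times n$ Boolean matrices reports, for each nonzero entry of their product, the smallest index that makes it nonzero. It is one of the basic ``intermediate'' matrix problems, whose best known running times lie between matrix multiplication time and cubic time. For two decades its fastest algorithm has been a blocking scheme that takes $\Omega(n^{2.5})$ time no matter how fast matrices can be multiplied. Recent bounds on rectangular matrix multiplication have brought that scheme to its limit of $n^{2.5+o(1)}$.

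Is the exponent $2.5$ a property of the problem, or only of the algorithm?

We show that it belongs to the algorithm: the Minimum Witness product can be computed deterministically in $O(n^{2.482})$ time. The same bound follows for all-pairs bottleneck paths in vertex-weighted directed graphs, and for finding the heaviest triangle through every edge of a vertex-weighted graph. More generally, two integer matrices can be preprocessed in $O(n^{2.482})$ time so that any partial sum $\sum_{k\leq r}A_{ik}B_{kj}$ is returned in $O(n^{0.482})$ time.

The main tool is a data structure for many matrix products of inner dimension about $\sqrt n$. It spends polynomially less time on each product than it would take to write that product down, and it returns any entry polynomially faster than by evaluating the inner product. It combines a truncated inclusion--exclusion formula on the Boolean cube with local decoding of Reed--Muller codes.
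\end{abstract}

\section{Introduction}

Boolean matrix multiplication tells us, for every pair $(i,j)$, whether there is a \emph{witness}, an index $k$ with $A_{ik}=B_{kj}=1$. Often the indices are ordered by weight, by time, or by position in a topological order, and what we need is the \emph{first} witness. This is the Minimum Witness product (\minw). It arose in the study of common ancestors in directed acyclic graphs~\cite{KL05,CKL07}, and it is the bottleneck in algorithms for heaviest triangles~\cite{VWY10} and for bottleneck paths in vertex-weighted graphs~\cite{SYZ11}.

The standard algorithm, due to Czumaj, Kowaluk and Lingas~\cite{KL05,CKL07}, cuts the range of $k$ into blocks of length $n^b$. It computes one rectangular matrix product per block, which tells each pair which block holds its first witness. Each pair then scans that block. Let $\omega(x,y,z)$ be the exponent of multiplying an $n^x\times n^y$ matrix by an $n^y\times n^z$ matrix, and let $\omega=\omega(1,1,1)$. The two phases take time
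\[
n^{1-b+\omega(1,b,1)+o(1)} \qquad\text{and}\qquad n^{2+b}.
\]
Later improvements, such as the exponent $2.529$ obtained from~\cite{LGU18}, came from better bounds on $\omega(1,b,1)$. Since each product has $n^2$ entries, no such bound can take the algorithm below $n^{2.5}$.

Lincoln, Polak and Vassilevska Williams~\cite{LPV20} observed that the same limit appears in many problems, which they called \emph{intermediate}, and asked whether the common exponent $2.5$ has an explanation. They singled out two problems, \minw and All-Pairs Shortest Paths (APSP) in directed unweighted graphs, and reduced both to the Min-Max product and to the All-Edges Monochromatic Triangle problem. An $n^{2.5}$ lower bound for either of the two would therefore account for the others.

Two developments of 2026 made this question concrete. First, OpenAI proved $\omega\leq 9/4$~\cite{OpenAI26}, and Uzna\'nski extended the proof to rectangular products, obtaining $\omega(1,\frac12,1)=2$~\cite{Uzn26} (see also~\cite{ABZ26}). The standard algorithm for \minw, and Zwick's algorithm for directed unweighted APSP~\cite{Zwick02}, thus both run in $n^{2.5+o(1)}$ time. Second, Alman and Vassilevska Williams~\cite{AV26} presented a truly subcubic algorithm for the $(\min,+)$-product. It speeds up the brute-force phase of Zwick's algorithm and gives $\Oh{n^{2.4999}}$ time for directed unweighted APSP~\cite{AV26,Uzn26}. Earlier, Grandoni et al.~\cite{GILPU21} had found one lowest common ancestor for every pair in less than $n^{2.5}$ time, by exploiting the freedom to choose which ancestor to report. For \minw itself, the best bound we know of is still $n^{2.5+o(1)}$~\cite[Section~7]{Uzn26}.

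\begin{center}\emph{Can minimum witnesses be computed in $\Oh{n^{2.5-\eps}}$ time for some $\eps>0$?}\end{center}

The scanning phase is not a $(\min,+)$-product, because different pairs scan different blocks. It is a problem about scattered entries of about $\sqrt n$ matrix products, each of inner dimension about $\sqrt n$. The algorithm of~\cite{AV26} does compute selected entries of a product, but only for inner dimension up to about $n^{0.12}$, since extended to $n^{0.172}$~\cite{Maj26}. Blocks that short would leave us with more than $n^{0.8}$ products, and the saving on each of them is far too small to pay for that.

\subsection{Our contributions}

We answer the question in the affirmative. Figure~\ref{fig:results} shows how our results depend on each other. All our algorithms are deterministic.

\begin{figure}[t]
\centering
\begin{tikzpicture}[every edge/.style={draw,thick}]
  \node (vbp)    at (0,1)    {\vbp};
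  \node (heavy)  at (0,0)    {\heavy};
  \node (latest) at (0,-1)   {\latest};
  \node (minw)   at (4,0)    {\minw};
  \node (prefix) at (7.6,0)  {\prefix};
  \node (thin)   at (11.4,0) {\thin};
  \path [->] (vbp) edge (minw);
  \path [->] (heavy) edge (minw);
  \path [->] (latest) edge (minw);
  \path [->] (minw) edge (prefix);
  \path [->] (prefix) edge (thin);
  \node [gray] at (0,-1.7)    {Theorem~\ref{thm:graphs}};
  \node [gray] at (4,-0.7)    {Theorem~\ref{thm:minw}};
  \node [gray] at (7.6,-0.7)  {Theorem~\ref{thm:prefix}};
  \node [gray] at (11.4,-0.7) {Theorem~\ref{thm:thin}};
\end{tikzpicture}
\caption{Our results. Each problem is solved using the problem it points to. For the four leftmost problems the running time drops from $n^{2.5+o(1)}$ to $\Oh{n^{2.482}}$. The two rightmost problems are data structure problems.}
\label{fig:results}
\end{figure}

\paragraph*{Witnesses and Graph Problems.}
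Our main result is the following.

\begin{restatable}{theorem}{ThmMinw}
\label{thm:minw}
\minw is in $\Oh{n^{2.482}}$ time. More generally, given also a positive integer $R_{ij}$ for every pair $(i,j)$, one can find the $R_{ij}$-th smallest witness of every pair, or report that it does not exist, in the same total time.
\end{restatable}

Hence neither of the two problems that~\cite{LPV20} placed at the base of the intermediate matrix problems requires $n^{2.5-o(1)}$ time.

Through known reductions~\cite{SYZ11,VWY10,CKL07}, the bound carries over to three graph problems, each of which contains \minw as a special case. They are all-pairs bottleneck paths in vertex-weighted directed graphs (\vbp), the heaviest triangle through every edge of a vertex-weighted graph (\heavy), and, for every pair of vertices of a DAG, the common ancestor that comes last in a prescribed topological order (\latest).

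\begin{restatable}{theorem}{ThmGraphs}
\label{thm:graphs}
\vbp, \heavy and \latest are in $\Oh{n^{2.482}}$ time.
\end{restatable}

\paragraph*{Data Structures for Matrix Products.}
Theorem~\ref{thm:minw} makes no use of the Boolean nature of the problem beyond a binary search. The search runs on a data structure for the \prefix problem: preprocess two $n\times n$ integer matrices so that, given $i$, $j$ and $r$, the sum $\sum_{k\leq r}A_{ik}B_{kj}$ can be returned quickly. Blocking gives preprocessing time $n^{2.5+o(1)}$ and query time $\Oh{n^{0.5}}$. We improve both.

\begin{restatable}{theorem}{ThmPrefix}
\label{thm:prefix}
\prefix can be solved with $\Oh{n^{2.4815}}$ preprocessing time and $\Oh{n^{0.4818}}$ query time.
\end{restatable}

The technical core is the \thin problem. Here we are given $\Oh{n^{1-b}}$ unrelated matrix products of shape $n\times n^b\times n$, and a query asks for one entry of one of them. For $b=1/2$ the products have $n^{2.5}$ entries in total, and each entry is an inner product of length $n^{0.5}$. Our preprocessing time is polynomially below the first number, and our query time is polynomially below the second.

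\begin{restatable}{theorem}{ThmThin}
\label{thm:thin}
For every constant $b\in[0.48,0.52]$, \thin can be solved with $\Oh{n^{2.4815}}$ preprocessing time and $\Oh{n^{0.4817}}$ query time.
\end{restatable}

This is an instance of a general trade-off, Theorem~\ref{thm:tradeoff}, which is stated in terms of $\omega(x,y,z)$. The bound of~\cite{Uzn26} enters only as a black box, when we substitute numbers.

\paragraph*{Techniques and Their Origins.}
We follow the plan of Alman and Vassilevska Williams~\cite{AV26}. Each output is written as a sum of \emph{shared} products, which are few overall and are precomputed, and \emph{private} products, which are few per output and are evaluated at query time. They obtain such a decomposition from an identity of Sch\"onhage~\cite{Sch81}. We need one that wastes much less of the matrix dimensions, and we build it in three steps.

First, we lay out the right-hand matrix on a Boolean cube, so that the outputs become inner products along subcubes in exponentially many directions. We add up the left-hand matrices of all directions and isolate one direction by inclusion--exclusion. The full formula is a Kronecker power of an identity of Strassen~\cite{Str87}, with its parameter set to $2$. Its first terms are our shared products.

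Second, we do not evaluate the remaining terms one by one. On each subcube they sum to a polynomial of low degree, and so they can be replaced by one private product per monomial. This use of low degree is in the spirit of the non-rigidity results of Alman and Williams~\cite{AW17}.

Third, the formula requires all directions to use the same right-hand matrix, whereas our inputs are unrelated. The proof of $\omega\leq9/4$ meets a similar obstacle and overcomes it by a separation lemma based on the Fourier transform~\cite{OpenAI26}. There each output depends on all copies of the computation, which would be too slow for a query. We instead encode the right-hand matrices with a Reed--Muller code and decode along lines~\cite{BF90}, as is done in batch codes~\cite{IKOS04}. A query then touches only $n^{\eps}$ copies.

\paragraph*{What Remains Open.}
We do not improve the running times of the Min-Max product, the Dominance product or All-Edges Monochromatic Triangle. Their algorithms rely on two matrices being sparse at once, and our encodings destroy sparsity. We also prove no new equivalence between intermediate problems. Finally, we have no reason to think that $2.482$ is the right exponent, and it is open whether \minw is any harder than matrix multiplication.

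\section{Preliminaries}

We first define our problems and then recall three tools. We work on a word RAM with $\Oh{\log n}$-bit words. Integer inputs have absolute value $n^{\Oh{1}}$, and vertex weights are only ever compared. Logarithms are binary, $[d]=\{1,\ldots,d\}$, and $H(x)=-x\log x-(1-x)\log(1-x)$. We use the standard estimates
\[
\frac{2^{dH(j/d)}}{d+1}\leq\binom dj\leq 2^{dH(j/d)}.
\]

\subsection{Problems previously in \texorpdfstring{$n^{2.5+o(1)}$}{n\^{}(2.5+o(1))} time}

\begin{definition}[Minimum Witness product, \minw]
The input is two $n\times n$ Boolean matrices $A$ and $B$. For each pair $(i,j)$, output the smallest $k$ with $A_{ik}=B_{kj}=1$, or $\infty$ if there is none.
\end{definition}

\begin{definition}[All-pairs vertex bottleneck paths, \vbp]
The input is a directed graph on $n$ weighted vertices. The capacity of a path is the smallest weight of a vertex on it, endpoints included. For each ordered pair of vertices, output the largest capacity of a path from the first to the second, if a path exists.
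\end{definition}

\begin{definition}[All-Edges Heaviest Triangle, \heavy]
The input is a graph on $n$ weighted vertices. For each edge, output a triangle of the largest total weight containing it, if one exists.
\end{definition}

\begin{definition}[All-pairs latest common ancestors, \latest]
The input is an $n$-vertex DAG with a topological order. For each pair of vertices, output the last vertex in this order from which both are reachable, if one exists.
\end{definition}

\subsection{Data structure problems}

\begin{definition}[\prefix]
Preprocess two $n\times n$ integer matrices $A$ and $B$. A query is a triple $i,j,r\in[n]$, and its answer is $\sum_{k=1}^{r}A_{ik}B_{kj}$.
\end{definition}

\begin{definition}[\thin]
Let $b\in(0,1)$ be a constant. Preprocess $\Oh{n^{1-b}}$ pairs of integer matrices, each consisting of an $n\times L$ matrix and an $L\times n$ matrix, where $L=\Oh{n^b}$. A query names one of the pairs and indices $i,j\in[n]$, and its answer is the $(i,j)$ entry of the product of that pair.
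\end{definition}

\subsection{Rectangular matrix multiplication}

\begin{lemma}[Uzna\'nski~{\cite[Theorem~1.1]{Uzn26}}, extending~\cite{OpenAI26}]
\label{lem:rect}
Over every field of characteristic zero, and for all constants $x,y,z>0$,
\[
\omega(x,y,z)\leq W(x,y,z):=\frac{(xy+yz+zx)^2}{4xyz}.
\]
\end{lemma}

The cited theorem takes $x\geq y\geq z$, which loses nothing because $\omega(x,y,z)$ is symmetric. It gives the bound $W(x,y,z)$ when $z>xy/(x+y)$ and the bound $x+y$ otherwise. The latter is never larger, since $(xy+z(x+y))^2\geq4xyz(x+y)$. Note that
\[
W(x,y,z)=\frac{(x+z)^2}{4xz}\,y+\frac{x+z}{2}+\frac{xz}{4y}
\]
is a convex function of $y$.

As usual, these exponents are attained, up to any fixed $\eps>0$, by recursively applying a fixed bilinear algorithm with rational coefficients~\cite{BCS97}. After denominators are cleared, all intermediate numbers have $\Oh{\log n}$ bits. The bounds therefore hold on the word RAM for integer matrices. They also hold for matrices over a prime field $\F_p$ with $p\leq n^{\Oh{1}}$, by lifting the entries to integers.

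\subsection{Sums over subsets}

\begin{lemma}[Yates's algorithm, trimmed as in~\cite{BHKK10}]
\label{lem:zeta}
Let $\cF$ be a family of subsets of $[d]$ that is closed under taking subsets, and let $f$ map $\cF$ to an abelian group. The values $\sum_{U\subseteq S}f(U)$ and $\sum_{U\in\cF,\,U\supseteq S}f(U)$, for all $S\in\cF$, can be computed with $\Oh{d|\cF|}$ additions.
\end{lemma}

\begin{proof}
For $e=1,\ldots,d$ in turn, go over all $S\in\cF$ containing $e$. For the first sum add the current value at $S\setminus\{e\}$ to the value at $S$. For the second sum add the current value at $S$ to the value at $S\setminus\{e\}$.
\end{proof}

Signs $(-1)^{|U|}$ and $(-1)^{|S|}$ can be applied before and after the summation. In particular, every function $F$ on $\{0,1\}^m$ has a unique multilinear expansion $F(c)=\sum_{T\subseteq[m]}F_T\prod_{e\in T}c_e$. Its coefficients are $F_T=\sum_{U\subseteq T}(-1)^{|T\setminus U|}F(\mathbf 1_U)$, and they can all be found with $\Oh{m2^m}$ additions and subtractions.

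\subsection{Local decoding of Reed--Muller codes}

\begin{lemma}[see~\cite{BF90,IKOS04}]
\label{lem:rm}
Let $\cQ$ be a set of size $M$, let $s\geq2$, let $q=\lceil M^{1/s}\rceil$, and let $p>sq$ be a prime. There are points $u_Q\in\F_p^s$ and functions $\Lambda_Q\colon\F_p^s\to\F_p$, for $Q\in\cQ$, with the following property. Let $(y_Q)_{Q\in\cQ}$ be any matrices of equal size over $\F_p$, and put $y^u=\sum_Q\Lambda_Q(u)\,y_Q$. Then for every $Q\in\cQ$ and every $v\in\F_p^s$,
\[
y_Q=-\sum_{\lambda\in\F_p\setminus\{0\}}y^{\,u_Q+\lambda v}.
\]
Each value $\Lambda_Q(u)$ can be computed with $\Oh{sq}$ field operations.
\end{lemma}

\begin{proof}
Choose distinct points $u_Q$ in the grid $\{0,\ldots,q-1\}^s$. Let $\Lambda_Q$ be the product of $s$ univariate Lagrange polynomials that equals $1$ at $u_Q$ and $0$ on the rest of the grid. Then $y^{u_Q}=y_Q$. Each entry of $y^{u_Q+\lambda v}$ is a polynomial in $\lambda$ of degree at most $s(q-1)\leq p-2$. Such a polynomial sums to zero over $\F_p$, because $\sum_\lambda\lambda^j=0$ for $0\leq j\leq p-2$.
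\end{proof}

\section{A Data Structure for Many Thin Products}

We begin with an identity for inner products along subcubes. We then use it to build the data structure, and we choose the parameters last.

For $S\subseteq[d]$ write $\overline S=[d]\setminus S$, and let $\{0,1\}^S$ be the set of assignments of bits to the coordinates in $S$. The restriction of an assignment $\pi$ to $S$ is $\pi_S$. For $c\in\{0,1\}^Q$ and $w\in\{0,1\}^{\overline Q}$, the combined point of $\{0,1\}^d$ is $(c,w)$. Fixing $w$ and varying $c$ traces out a subcube in \emph{direction} $Q$.

The simplest case shows the idea. Let $y$ be a function on the cube, and let each direction $e\in[d]$ have a function $x_e$ of one bit. We want $\sum_c x_e(c)\,y(c,w)$ for each of the $d2^{d-1}$ edges of the cube. Put $X(\pi)=\sum_e x_e(\pi_e)$. Along an edge in direction $e$, the difference $x_e-X$ is constant. Hence
\[
\sum_c x_e(c)\,y(c,w)=\sum_c X(c,w)\,y(c,w)-\Big(\sum_{e'\neq e}x_{e'}(w_{e'})\Big)\Big(\sum_c y(c,w)\Big).
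\]
The products $X(\pi)y(\pi)$ are shared, and there are only $2^d$ of them. Once they are known, each edge needs one more product instead of two. The next lemma does the same for subcubes of dimension $m$, with a parameter $g$ that trades shared products for private ones.

\begin{lemma}
\label{lem:cube}
Let $0\leq g<m\leq d/2$, let $\cQ$ be the family of $m$-element subsets of $[d]$, and let $M=|\cQ|$. Over a commutative ring, suppose we are given
\begin{itemize}
\item an $n_1\times n_2$ matrix $x_Q(c)$ for every $Q\in\cQ$ and $c\in\{0,1\}^Q$, and
\item an $n_2\times n_3$ matrix $y(\pi)$ for every $\pi\in\{0,1\}^d$.
\end{itemize}
With $\Oh{d^2M2^d}$ additions and subtractions of matrices of these two shapes, one can compute
\begin{itemize}
\item \emph{shared pairs} $X_S(\sigma),Y_S(\sigma)$, for $S\subseteq[d]$ with $|S|\leq g$ and $\sigma\in\{0,1\}^{\overline S}$, and
\item \emph{private pairs} $X'_{Q,w}(T),Y'_{Q,w}(T)$, for $Q\in\cQ$, $w\in\{0,1\}^{\overline Q}$ and $T\subseteq Q$ with $|T|<m-g$,
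\end{itemize}
each consisting of an $n_1\times n_2$ matrix and an $n_2\times n_3$ matrix, such that for all $Q$ and $w$,
\begin{equation}
\label{eq:cube}
\sum_{c\in\{0,1\}^Q}x_Q(c)\,y(c,w)
=\sum_{\substack{S\subseteq Q\\|S|\leq g}}(-1)^{|S|}\sum_{\substack{\sigma\in\{0,1\}^{\overline S}\\ \sigma_{\overline Q}=w}}X_S(\sigma)\,Y_S(\sigma)
+\sum_{\substack{T\subseteq Q\\|T|<m-g}}X'_{Q,w}(T)\,Y'_{Q,w}(T).
\end{equation}
\end{lemma}

\begin{proof}
Define the shared pairs by
\[
X_S(\sigma)=\sum_{\substack{Q'\in\cQ\\Q'\cap S=\emptyset}}x_{Q'}(\sigma_{Q'}),
\qquad
Y_S(\sigma)=\sum_{\pi:\ \pi_{\overline S}=\sigma}y(\pi).
\]
For $\pi\in\{0,1\}^d$ we write $X_S(\pi)$ for $X_S(\pi_{\overline S})$. Expanding $Y_S$, we get for every $S\subseteq Q$
\[
\sum_{\sigma:\ \sigma_{\overline Q}=w}X_S(\sigma)\,Y_S(\sigma)=\sum_{c\in\{0,1\}^Q}X_S(c,w)\,y(c,w).
\]
So the left-hand side of~\eqref{eq:cube}, minus the shared part of the right-hand side, equals $\sum_c E_Q(c,w)\,y(c,w)$, where
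\[
E_Q(\pi)=x_Q(\pi_Q)-\sum_{S\subseteq Q,\ |S|\leq g}(-1)^{|S|}X_S(\pi).
\]

We claim that for fixed $w$, the function $c\mapsto E_Q(c,w)$ has degree less than $m-g$. Take $Q'\in\cQ$ and let $z=|Q\setminus Q'|$. The matrix $x_{Q'}(\pi_{Q'})$ occurs in $X_S(\pi)$, for $S\subseteq Q$, exactly when $S\subseteq Q\setminus Q'$. Its coefficient in the sum over $S$ is therefore $\sum_{j=0}^{g}(-1)^j\binom zj$. If $z=0$, then $Q'=Q$ and the coefficient is $1$, which cancels the first term of $E_Q$. If $1\leq z\leq g$, then the coefficient is $(1-1)^z=0$. Thus $E_Q(\pi)$ is an integer combination of matrices $x_{Q'}(\pi_{Q'})$ with $|Q\cap Q'|<m-g$. With $w$ fixed, each of them depends on fewer than $m-g$ coordinates of $c$. This proves the claim.

Let $X'_{Q,w}(T)$ be the coefficient of $\prod_{e\in T}c_e$ in the multilinear expansion of $E_Q(c,w)$, and let
\[
Y'_{Q,w}(T)=\sum_{c\in\{0,1\}^Q}\Big(\prod_{e\in T}c_e\Big)\,y(c,w).
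\]
By the claim, $\sum_cE_Q(c,w)\,y(c,w)=\sum_{|T|<m-g}X'_{Q,w}(T)\,Y'_{Q,w}(T)$, which gives~\eqref{eq:cube}.

It remains to count operations. Let $\cF$ be the family of subsets of $[d]$ of size at most $m$. As $m\leq d/2$, we have $|\cF|\leq(m+1)M$. For each $\pi\in\{0,1\}^d$ we apply Lemma~\ref{lem:zeta} to $\cF$ three times. The first application gives $G_U=\sum_{Q'\supseteq U}x_{Q'}(\pi_{Q'})$ for all $U\in\cF$. The second gives $X_S(\pi)=\sum_{U\subseteq S}(-1)^{|U|}G_U$, which is correct by inclusion--exclusion. The third, applied to the function equal to $(-1)^{|S|}X_S(\pi)$ for $|S|\leq g$ and to zero elsewhere, gives $E_Q(\pi)$ for all $Q\in\cQ$. Altogether this takes $\Oh{d^2M2^d}$ operations.

Each $Y_S(\sigma)$ with $S\neq\emptyset$ is the sum of two matrices $Y_{S\setminus\{e\}}(\cdot)$, so all of them take at most $|\cF|2^d$ additions. Finally, for each of the $M2^{d-m}$ p(irs $(Q,w)$, Lemma~\ref{lem:zeta} on the subsets of $Q$ yields all $X'_{Q,w}(T)$ and $Y'_{Q,w}(T)$ with $\Oh{m2^m}$ operations.
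\end{proof}

Now we turn the identity into a data structure. We take $M$ input pairs at a time and assign a direction to each. Lemma~\ref{lem:cube} allows only one function $y$, so we apply it once for every point $u$ of a Reed--Muller encoding of the $M$ right-hand matrices. This multiplies the work by about $M$. The cost is recovered because a direction $Q$ can decode its own matrix from almost $M$ disjoint lines through $u_Q$, and it uses a different group of rows on each line.

\begin{theorem}
\label{thm:tradeoff}
Fix constants $b\in(0,1)$, $t>0$ and $0<\beta/2<\xi<\beta\leq1/3$. Put
\[
\rho=tH(\beta),\qquad \gamma=t(1-\beta),\qquad \delta=t\beta,\qquad
\nu=t\big(H(\xi)+1-\xi\big),\qquad \mu=t\beta H(\xi/\beta),
\]
and suppose that $\rho\leq1-b$, $\gamma<1$ and $\delta<b$. Then, for every $\eps>0$, \thin can be solved with $\Oh{n^{P+\eps}}$ preprocessing time and $\Oh{n^{K+\eps}}$ query time, where
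\begin{align*}
P&=\max\big\{1-b+\nu+\omega(1-\rho,\,b-\delta,\,1-\gamma),\ \ 2+\rho,\ \ 2+\gamma\big\},\\
K&=\max\big\{b-\delta+\mu,\ \ \delta\log3\big\}.
\end{align*}
\end{theorem}

\begin{proof}
Assume that $n$ is large and $\eps\leq1$. Let $d=\lfloor t\log n\rfloor$, $m=\lfloor\beta d\rfloor$ and $g=\lfloor\xi d\rfloor$, so that $m/2<g<m\leq d/3$. Let $\cQ$ and $M=\binom dm$ be as in Lemma~\ref{lem:cube}. Then
\[
n^{\rho-o(1)}\leq M\leq n^\rho,\qquad 2^{d-m}=\Th{n^\gamma},\qquad 2^m=\Th{n^\delta}.
\]
The function $H(x)-x$ is increasing on $[0,1/3]$, so the number of shared pairs is
\begin{equation}
\label{eq:shared}
\sum_{j\leq g}\binom dj2^{d-j}\leq(g+1)\,2^{d(H(\xi)+1-\xi)}\leq n^{\nu+o(1)}.
\end{equation}
Since $m-g<m/2$, the number of private pairs for fixed $Q$ and $w$ is
\begin{equation}
\label{eq:private}
\sum_{j<m-g}\binom mj\leq m\,2^{mH(g/m)}\leq n^{\mu+o(1)}.
\end{equation}

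\emph{Choice of the field.}
Let $s=\lceil2/\eps\rceil$ and $q=\lceil M^{1/s}\rceil$. All answers have absolute value $n^{\Oh{1}}$, and $q=n^{\Omega(1)}$. By the Chinese remainder theorem it is enough to compute the answers modulo a constant number of primes, which we take to be the smallest primes greater than $sq$. By Bertrand's postulate they are all $\Th{q}$. We build a separate structure for each of them. So fix one such prime $p$ and work over $\F_p$. Note that $p^s=\Th{M}$ and $p=\Oh{n^{\eps/2}}$.

\emph{Blocks.}
Split the input pairs into batches of $M$, filling the last batch with zero matrices. Because $M\leq n^{1-b}$, there are $\Oh{n^{1-b}/M}$ batches. Consider one batch, and name its pairs $(A_Q,B_Q)$ for $Q\in\cQ$.

Let $V=\{v\in\F_p^s: v_1=1\}$. After padding with zeros, cut the rows of $A_Q$ into $p^{s-1}$ equal groups indexed by $v\in V$. Cut the inner dimension into $2^m$ equal groups indexed by $c\in\{0,1\}^Q$. Cut the columns of $B_Q$ into $2^{d-m}$ equal groups indexed by $w\in\{0,1\}^{\overline Q}$. This gives blocks $A_Q[v,c]$ of size $n_1\times n_2$ and blocks $B_Q[c,w]$ of size $n_2\times n_3$, where
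\[
n_1=\Oh{pn/M},\qquad n_2=\Oh{n^{b-\delta}},\qquad n_3=\Oh{n^{1-\gamma}}.
\]

\emph{Encoding.}
Take $u_Q$ and $\Lambda_Q$ from Lemma~\ref{lem:rm}. For every $u\in\F_p^s$ define
\[
y^u(\pi)=\sum_{Q\in\cQ}\Lambda_Q(u)\,B_Q[\pi_Q,\pi_{\overline Q}],
\qquad
x^u_Q(c)=\begin{cases}A_Q[v,c]&\text{if }u=u_Q+\lambda v\text{ with }\lambda\neq0,\ v\in V,\\0&\text{otherwise.}\end{cases}
\]
The second definition is unambiguous, because $\lambda$ is the first coordinate of $u-u_Q$. For each fixed $\pi=(c,w)$, Lemma~\ref{lem:rm} gives $B_Q[c,w]=-\sum_{\lambda\neq0}y^{u_Q+\lambda v}(c,w)$ for all $v\in V$. Therefore block $(v,w)$ of the product $A_QB_Q$ equals
\begin{equation}
\label{eq:decode}
\sum_{c}A_Q[v,c]\,B_Q[c,w]
=-\sum_{\lambda\neq0}\ \sum_{c\in\{0,1\}^Q}x_Q^{u_Q+\lambda v}(c)\ y^{u_Q+\lambda v}(c,w).
\end{equation}
For each $\lambda$, the inner sum is the left-hand side of~\eqref{eq:cube} for the matrices attached to the point $u=u_Q+\lambda v$.

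\emph{Preprocessing.}
For every batch and every $u\in\F_p^s$ we do three things. We form the matrices $x_Q^u(c)$ and $y^u(\pi)$. We apply Lemma~\ref{lem:cube} to them and store the private pairs. We multiply every shared pair by fast matrix multiplication and store the product. Stored matrices are kept in tries keyed by their indices, so any entry can be accessed in $\Oh{\log n}$ time.

The number of choices of a batch and a point $u$ is $\Oh{(n^{1-b}/M)\cdot p^s}=\Oh{n^{1-b}}$. For each choice, the values $\Lambda_Q(u)$ take $\Oh{Mq}$ time, which is dominated by what follows. Forming the matrices and applying Lemma~\ref{lem:cube} take $\Ot{M2^d}$ entrywise operations on blocks. As $t=\gamma+\delta$, their cost is
\[
\Ot{M2^d(n_1n_2+n_2n_3)}=\Ot{p\,n^{1+b+\gamma}+n^{1+b+\rho}}.
\]
Since $n_1\leq p\,n^{1-\rho+o(1)}$, one shared pair can be multiplied in $p\,n^{\omega(1-\rho,b-\delta,1-\gamma)+o(1)}$ time. Using~\eqref{eq:shared} and summing over the $\Oh{n^{1-b}}$ choices, the total is at most $p\,n^{P+o(1)}=\Oh{n^{P+\eps}}$.

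\emph{Queries.}
A query determines a batch, a direction $Q$, a block $(v,w)$, and a position $(i',j')$ inside that block. We evaluate entry $(i',j')$ of~\eqref{eq:decode}, using~\eqref{eq:cube} for each of the $p-1$ values of $\lambda$. The shared part of~\eqref{eq:cube} has at most $\sum_{S\subseteq Q}2^{m-|S|}=3^m\leq n^{\delta\log3}$ terms, and each is a single lookup. For each private term we take the inner product of row $i'$ of $X'_{Q,w}(T)$ with column $j'$ of $Y'_{Q,w}(T)$, which has length $n_2$. By~\eqref{eq:private}, the query time is at most
\[
p\cdot\big(n^{\delta\log3}+n^{\mu+b-\delta}\big)\cdot n^{o(1)}=\Oh{n^{K+\eps}}.\qedhere
\]
\end{proof}

Before choosing the parameters exactly, let us see where the saving comes from when $b=1/2$. With the values below, each input pair has about $n^{0.882}$ output blocks, and we compute only about $n^{0.850}$ shared products per input pair. Multiplying a shared pair costs a factor of about $n^{0.012}$ more than writing the result down, so preprocessing saves a factor of about $n^{0.02}$. A query evaluates about $n^{0.138}$ private terms in place of $n^{0.157}$ original ones, which is a similar saving.

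\ThmThin*
\begin{proof}
Write $\Delta=b-0.507$, so that $\Delta\in[-0.027,0.013]$. We apply Theorem~\ref{thm:tradeoff} with
\[
t=0.56,\qquad\beta=0.28,\qquad\xi=0.205+1.23\,\Delta.
\]
Then $\xi\in[0.171,0.221]\subset(\beta/2,\beta)$. We have $\gamma=0.4032$, $\delta=0.1568$ and $\rho=0.56\,H(0.28)=0.47905\ldots\leq1-b$, so the hypotheses hold. The terms $2+\rho$ and $2+\gamma$ of $P$ are below $2.48$, and the term $\delta\log3$ of $K$ is below $0.25$. It remains to bound the first term of each maximum.

Both $\nu$ and $\mu$ are concave functions of $\xi$, so they lie below their tangents at $\xi=0.205$. Their derivatives are $\nu'=t\big(\log\frac{1-\xi}{\xi}-1\big)$ and $\mu'=t\log\frac{\beta-\xi}{\xi}$. At $\xi=0.205$ we have, to within $10^{-6}$,
\[
\nu=0.855017,\qquad\nu'=0.534985,\qquad\mu=0.131457,\qquad\mu'=-0.812370.
\]
For $\Delta$ in our range this gives
\[
\nu\leq0.85502+0.658\,\Delta\qquad\text{and}\qquad\mu\leq0.13147-\Delta.
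\]
The second inequality yields $b-\delta+\mu\leq0.507-0.1568+0.13147=0.48167$.

For the preprocessing time, we use $1-\rho\leq0.521$, the monotonicity of $\omega(x,y,z)$, and Lemma~\ref{lem:rect}. The first term of $P$ is then at most
\[
F(b)=1-b+0.85502+0.658\,(b-0.507)+W(0.521,\ b-0.1568,\ 0.5968).
\]
This function is convex, so it suffices to evaluate it at the two endpoints:
\begin{align*}
F(0.48)&\leq0.52+0.837254+1.124105<2.4814,\\
F(0.52)&\leq0.48+0.863574+1.137802<2.4814.
\end{align*}
Thus $P<2.4814$ and $K\leq0.48167$. Taking $\eps=10^{-5}$ finishes the proof.
\end{proof}

\section{Algorithms for Matrix and Graph Problems}

We first solve \prefix. Blocks of length $n^{0.52}$ are few enough that their products can be computed in full. Blocks of length $n^{0.48}$ are short enough to be scanned. Theorem~\ref{thm:thin} covers every scale in between.

\ThmPrefix*
\begin{proof}
Let $\eta=10^{-4}$. For $\ell=0,1,\ldots,400$ put
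\[
b_\ell=0.48+\ell\eta\qquad\text{and}\qquad L_\ell=\lceil n^{0.48}\rceil\cdot\lceil n^\eta\rceil^\ell=\Th{n^{b_\ell}}.
\]
Pad the inner dimension with zeros to a multiple of $L_{400}$. For each $\ell$, cut it into consecutive \emph{level-$\ell$ blocks} of length $L_\ell$. A block $I$ defines a pair of matrices, namely the columns of $A$ and the rows of $B$ with indices in $I$. The $(i,j)$ entry of their product is $\sum_{k\in I}A_{ik}B_{kj}$.

At level $400$ we compute the products of all $\Oh{n^{0.48}}$ blocks explicitly, and we store their prefix sums. By Lemma~\ref{lem:rect}, the exponent of this step is at most
\[
0.48+W(1,0.52,1)=2+\frac1{2.08}<2.481.
\]
At each level $\ell<400$, the $\Oh{n^{1-b_\ell}}$ blocks form an instance of \thin with $b=b_\ell$, and we preprocess it by Theorem~\ref{thm:thin}. There are constantly many levels, so the total time is $\Oh{n^{2.4815}}$.

Every prefix $\{1,\ldots,r\}$ is a disjoint union of an initial run of level-$400$ blocks, fewer than $\lceil n^\eta\rceil$ blocks of each level $\ell<400$, and fewer than $L_0$ single indices. We read the first part from the stored prefix sums, make one query for each of the smaller blocks, and add the remaining terms directly. This takes $\Oh{n^{\eta+0.4817}+n^{0.48}}=\Oh{n^{0.4818}}$ time.
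\end{proof}

Our main theorem now follows by binary search.

\ThmMinw*
\begin{proof}
Treat $A$ and $B$ as integer $(0,1)$ matrices and preprocess them by Theorem~\ref{thm:prefix}. A query $(i,j,r)$ returns the number of witnesses of $(i,j)$ that are at most $r$. This number is nondecreasing in $r$, and the $R_{ij}$-th smallest witness is the least $r$ at which it reaches $R_{ij}$. We find this $r$, or learn that there is none, with $\Oh{\log n}$ queries. The total time is $\Oh{n^{2.4815}+n^2\cdot n^{0.4818}\log n}=\Oh{n^{2.482}}$. \minw is the case in which every $R_{ij}$ equals $1$.
\end{proof}

Finally, we turn to the graph problems. The reductions are essentially those of~\cite{VWY10,CKL07,SYZ11}, and we include them for completeness. They use the fact that a Boolean product, and hence a transitive closure~\cite{FM71}, can be computed in $\Oh{n^{2.3}}$ time, which follows from Lemma~\ref{lem:rect}.

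\ThmGraphs*
\begin{proof}
For \heavy, number the vertices in order of nonincreasing weight. The heaviest triangle through an edge $\{i,j\}$ uses the common neighbor of $i$ and $j$ with the smallest number. This is the $(i,j)$ entry of the Minimum Witness product of the adjacency matrix with itself.

For \latest, number the vertices in reverse topological order. Use the transitive closure to form the matrix $A$ with $A_{ik}=1$ if and only if $i$ is reachable from $k$. The answers are the entries of the Minimum Witness product of $A$ and its transpose.

For \vbp, again number the vertices of the graph $G$ in order of nonincreasing weight. Let $A_{ik}=1$ if and only if there is a path from $i$ to $k$ that uses only vertices of $[k]$, where paths of length zero are allowed. Define $B_{kj}$ in the same way for paths from $k$ to $j$. Then $k$ is a witness of $(i,j)$ exactly when some walk from $i$ to $j$ has $k$ as its highest-numbered vertex. So the largest capacity of a path from $i$ to $j$ is the weight of the minimum witness of $(i,j)$. The matrix $B$ is the transpose of the matrix $A$ of the reversed graph, so it is enough to show how to compute $A$.

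Split the vertices into the first half $V_1$ and the second half $V_2$. The columns of $A$ indexed by $V_1$ are obtained recursively from $G[V_1]$, and they are zero in the rows indexed by $V_2$. With one transitive closure and a constant number of Boolean products, compute the matrix $C$ in which $C_{ij}=1$ if and only if some path from $i$ to $j$ has all its internal vertices in $V_1$. Let $G'$ be the graph on $V_2$ whose edges are given by $C$. For $k\in V_2$ we have $V_1\subseteq[k]$, so the $V_2\times V_2$ part of $A$ is obtained recursively from $G'$. For $i\in V_1$ and $k\in V_2$, consider the first vertex of a path that lies in $V_2$. It shows that $A_{ik}=\bigvee_{j\in V_2}(C_{ij}\wedge A_{jk})$, which is one more Boolean product. The running time satisfies $T(n)\leq2T(\lceil n/2\rceil)+\Oh{n^{2.3}}$, so $T(n)=\Oh{n^{2.3}}$.

In all three cases the total time is dominated by one call to the algorithm of Theorem~\ref{thm:minw}.
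\end{proof}

\end{document}
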